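# Minimal group actions on punctured spheres

Claude

*Autonomous unpublished manuscript*

## A rank two version of the Le Calvez–Yoccoz theorem

**Abstract.** We prove that two commuting homeomorphisms of the plane always generate an action with a non-dense orbit. If this action of ℤ² is free and preserves orientation, the points with non-dense orbit form a dense set. We also prove that a minimal group of homeomorphisms of a sphere with at least three punctures has finite centre. Together, these results determine for which k and n the group ℤᵏ acts minimally on the sphere minus n points. The case k = 1 is the theorem of Le Calvez and Yoccoz.

**Keywords.** Homeomorphism, surface, minimal action, Brouwer.

**AMS classification.** 37E30, 37B05, 37C85.

## 1 Introduction

### 1.1 Context

A group action is *minimal* if all its orbits are dense. In the Scottish Book, S. Ulam asked whether the plane minus a point carries a minimal homeomorphism. P. Le Calvez and J.-C. Yoccoz [LCY] showed that it does not, and that neither does any finitely punctured sphere.

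### 1.2 The problem

What happens when one homeomorphism is replaced by several commuting ones? On the plane, Brouwer theory rules out minimal actions of ℤ, while three well-chosen translations generate a minimal action of ℤ³. One case remains:

*Can ℤ² act minimally on the plane?*

We recall this question from F. Le Roux's work on free planar actions [LR2], and we know of no published answer.

A negative answer contains the solution of Ulam's problem, because a lift of an annulus homeomorphism commutes with the deck translation. The new difficulty is that an arbitrary action of ℤ² comes with no annulus. Even for a free action, the quotient of the plane by each non-trivial element may fail to be Hausdorff.

### 1.3 Results

We show that the answer is no. We also show that no abelian group, of any rank, acts minimally on a sphere with at least three punctures. It follows that ℤᵏ acts minimally on the sphere minus n points exactly when n = 1 and k ≥ 3, or n = 2 and k ≥ 2.

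### 1.4 Strategy and tools

A similar picture appears in Le Roux's memoir [LR1]. There, a homeomorphism of the sphere with exactly two fixed points, of index different from 1, is studied through its lifts to the universal cover of the annulus. These lifts are commuting Brouwer homeomorphisms, governed by chains of free discs. One of them is canonical, and all the others are conjugate to translations.

Here no annulus is given. Starting from a minimal action of ℤ² on the plane, we use chains of free discs to show that at most one direction of ℤ² fails to act properly. Some generator can then serve as a deck translation. This recovers the missing annulus, where an index argument applies.

With three or more punctures we again lift the dynamics, this time to the universal cover of a hyperbolic surface. A wandering orbit selects a cusp of the cover, and minimality forces all orbits to select the same one.

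### 1.5 Outline

Part I states the results and discusses their limits. Part II collects the tools. Part III contains the proofs.

# Part I. Presentation of the results

## 2 Some classical results

A *Brouwer homeomorphism* is an orientation-preserving homeomorphism of the plane without fixed points. A set E is *free* for h if h(E) ∩ E = ∅. An *open disc* is a subset homeomorphic to ℝ².

**Theorem 2.1** (Brouwer; Franks' lemma [F1], see also [LR1]). *Let h be a Brouwer homeomorphism.*

1. *A free open disc is disjoint from its images under hᵏ for all k ≠ 0. In particular, h has no periodic point, and its orbits are closed and discrete.*
2. *There is no sequence O₀, O₁, …, O_r = O₀, with r ≥ 1, of free open discs, pairwise equal or disjoint, such that each Oᵢ₊₁ meets a positive iterate of Oᵢ.*

**Theorem 2.2** (Le Calvez [LC1], see also [LC2]; Franks [F2] in the area-preserving case). *An orientation-preserving homeomorphism of the sphere with no wandering point and at least three fixed points has infinitely many periodic points.*

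We also use Kerékjártó's theorem [CK]: an orientation-preserving homeomorphism of the sphere of finite order is conjugate to a rotation.

## 3 Statements

**Theorem 3.1** (the plane). *Every action of ℤ² on the plane by homeomorphisms has an orbit that is not dense. If the action is free and preserves orientation, the points with non-dense orbit form a dense set.*

**Theorem 3.2** (at least three punctures). *Let K be a finite subset of 𝕊² with at least three points. Every minimal group of homeomorphisms of 𝕊² ∖ K has finite centre.*

**Corollary 3.3.** *Suppose that a finitely generated virtually nilpotent group of Hirsch length k acts minimally on the sphere minus n points, with n ≥ 0. Then n = 1 and k ≥ 3, or n = 2 and k ≥ 2. All these pairs (n, k) are realized by actions of ℤᵏ.*

No smoothness or invariant measure is assumed.

## 4 Antecedents

**Rank one.** The case of ℤ is due to Le Calvez and Yoccoz [LCY]. J. Franks [F3] gave a second proof using the Conley index. Proposition 7.1 below is his argument, reproduced because we need it for arbitrary plane domains. These results settle the planar question when a generator is already known to be conjugate to a translation.

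**Commuting Brouwer homeomorphisms.** The statement about lifts quoted in §1.4 is in [LR1]. Free actions of the Klein bottle group are analysed in [LR2]. Lemma 6.2 is Franks' argument on positively and negatively returning discs [F1], with the deck translation replaced by any commuting Brouwer homeomorphism. Our new steps are Propositions 8.1 and 8.3.

**Fixed point theorems.** Franks, Handel and Parwani [FHP] find a global fixed point for finitely generated abelian groups of orientation-preserving C¹ diffeomorphisms of the plane with an invariant compact set. Ribón [R] extends this to nilpotent groups. Béguin, Le Calvez, Firmo and Miernowski [BLFM] treat invariant probability measures, under conditions at infinity. None of these results applies to our planar question, since a Brouwer homeomorphism preserves neither a non-empty compact set nor a probability measure.

## 5 Examples, limits of the results, questions

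### 5.1 Minimal actions

By Kronecker's theorem, the translations by 1, i and √2 + i√3 generate a minimal action of ℤ³ on ℂ. The last two induce a minimal action of ℤ² on the annulus ℂ/ℤ. Adding further translations gives all the pairs listed in Corollary 3.3.

### 5.2 Limits

The following examples are not used in the proofs.

*Dense orbits can exist.* Besicovitch [B] constructed skew products of the open annulus, over an irrational rotation, with a dense orbit. Their lifts give free actions of ℤ² on the plane with a dense orbit.

*Proper elements need not exist.* The time 1 and time √2 maps of the Reeb flow generate a free action of ℤ² in which no non-trivial element acts properly. So Proposition 8.1 needs minimality.

*The number of punctures must be finite.* A suitable time map of an irrational flow on the torus, stopped at one point, is minimal on the punctured torus. Its lift to an infinite cyclic cover, together with the deck group, gives a minimal action of ℤ² on a sphere minus a countable set.

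### 5.3 A question we do not answer

**Question.** Can a finitely generated abelian group act minimally on the open annulus if none of its elements has a wandering point?

# Part II. Preliminary results

## 6 Brouwer theory

### 6.1 Proper actions and singular pairs

**Definition 6.1.** Let Ω be an open set invariant under a homeomorphism h. We say that h *acts properly on* Ω if, for every compact C ⊂ Ω, we have hᵏ(C) ∩ C = ∅ for all but finitely many k. A pair (x, y) of points of Ω is *singular* for h if there are sequences xⱼ → x and kⱼ → +∞ such that h^{kⱼ}(xⱼ) → y.

By compactness, h acts properly on Ω if and only if it has no singular pair in Ω. If h does not act properly, then neither does h²: replace C by C ∪ h(C).

### 6.2 Returns of a free disc

**Lemma 6.2.** *Let u and v be commuting Brouwer homeomorphisms, and let O be an open disc that is free for both. There are no positive integers a, b, m, n such that*

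$$u^{a}v^{m}(O)\cap O\neq\emptyset \qquad\text{and}\qquad u^{-b}v^{n}(O)\cap O\neq\emptyset .$$

*Proof.* Suppose that such integers exist, and set Oⱼ = uʲ(O) for j ∈ ℤ. These discs are pairwise disjoint by Theorem 2.1(1). They are free for v because u and v commute.

For every j, the hypotheses give

$$v^{n}(O_j)\cap O_{j+b}\neq\emptyset \qquad\text{and}\qquad v^{m}(O_j)\cap O_{j-a}\neq\emptyset .$$

Use the first relation a times and then the second b times. The resulting sequence

$$O_0,\ O_b,\ \dots,\ O_{ab},\ O_{ab-a},\ \dots,\ O_0$$

contradicts Theorem 2.1(2) for v. □

The lemma does not require the family (Oⱼ) to be locally finite. This is why it can be used before any element is known to act properly.

### 6.3 Subgroups of finite index

**Lemma 6.3.** *If G acts minimally on a connected space X, then so does every subgroup H of finite index.*

*Proof.* We may assume that H is normal. Let C be a non-empty closed H-invariant set. It has finitely many translates under G.

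Choose a family of translates, as large as possible, whose intersection C₀ is non-empty. By maximality, any two translates of C₀ are equal or disjoint. Their union is closed and G-invariant, so it equals X. Connectedness gives C₀ = X, and hence C = X. □

## 7 Minimal homeomorphisms of plane domains

**Proposition 7.1** (after Franks [F3]). *Let f be an orientation-preserving homeomorphism of 𝕊², and let W be a non-empty connected invariant open set. Then f is not minimal on W.*

*Proof.* Suppose that it is. The compact set K = 𝕊² ∖ W then contains all periodic points of f.

Choose a round open disc D whose closure lies in W. Every orbit in W meets D. Hence K is the maximal invariant subset of 𝕊² ∖ D, and it lies in the interior of that set. Thus K is an isolated invariant set. By Birkhoff's transitivity theorem, a dense set of points of W have both half-orbits dense in W.

**The Conley index.** The theory of filtration pairs ([FR], [F3]) provides a compact surface M ⊂ 𝕊² ∖ D containing K in its interior, and a compact subpolyhedron M⁻ of ∂M, with the following two properties.

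- Define φ on the pointed space M/M⁻ by φ(x) = f(x) when both x and f(x) lie in M ∖ M⁻, and let φ take the base point as its value otherwise. Then φ is continuous.
- If φ_q denotes the induced map on reduced rational homology in degree q, the fixed point index of K for fⁿ equals tr φ₀ⁿ − tr φ₁ⁿ + tr φ₂ⁿ.

Since K contains every fixed point of fⁿ, the Lefschetz formula gives

$$\operatorname{tr}\varphi_0^n-\operatorname{tr}\varphi_1^n+\operatorname{tr}\varphi_2^n=2\qquad(n\ge 1).\tag{1}$$

**Degrees 0 and 2.** In degree 0, a basis is given by the components C of M that miss M⁻. A non-zero coefficient from C to C′ implies f(C) ⊂ C′.

In degree 2, a basis is given by the components C with ∂C ⊂ M⁻. A non-zero coefficient from C to C′ implies C′ ⊂ f(C).

If φ₀ or φ₂ were not nilpotent, there would be a cycle of such inclusions. Some component of M would then have all its forward iterates, or all its backward iterates, inside M. But every component contains a non-empty open subset of W near its boundary. It therefore contains a point both of whose half-orbits meet D. So φ₀ and φ₂ are nilpotent.

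**Conclusion.** Equation (1) now says that tr φ₁ⁿ = −2 for all n ≥ 1. By Dirichlet's simultaneous approximation theorem, there is an n ≥ 1 for which the n-th powers of all eigenvalues of φ₁ have non-negative real part. This is a contradiction. □

# Part III. Proofs of the theorems

## 8 Statements of the intermediate results

We say that a pair (G, Ω) satisfies **hypothesis (H)** if:

- G is a group isomorphic to ℤ², acting freely on the plane by orientation-preserving homeomorphisms;
- Ω is a non-empty connected G-invariant open set on which G acts minimally.

**Proposition 8.1** (at most one exceptional direction). *Under hypothesis (H), of any two linearly independent elements of G, at least one acts properly on Ω.*

**Lemma 8.2** (filling the holes). *Under hypothesis (H), there is a G-invariant open disc Ω̂ ⊃ Ω such that every non-trivial element of G acting properly on Ω also acts properly on Ω̂.*

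**Proposition 8.3** (central elements do not wander). *Let K ⊂ 𝕊² be finite with at least three points, and let G be a minimal group of homeomorphisms of Σ = 𝕊² ∖ K. Let v be a central element of G whose extension to the sphere fixes each point of K. Then v has no wandering point.*

## 9 Proof of the theorems from these results

### 9.1 The plane

**Claim 9.1.** *No pair (G, Ω) satisfies hypothesis (H).*

*Proof.* Suppose that one does. By Proposition 8.1, G has a basis (w, g) such that w acts properly on Ω. By Lemma 8.2, w acts freely and properly on the disc Ω̂.

The quotient A = Ω̂/⟨w⟩ is therefore a Hausdorff orientable surface with fundamental group ℤ, that is, an open annulus. The element g induces an orientation-preserving homeomorphism f of A, which extends to the sphere obtained by adding the two ends.

The set W = Ω/⟨w⟩ is open, connected and f-invariant. The orbits of f in W are the images of the orbits of G in Ω, so they are all dense in W. This contradicts Proposition 7.1. □

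*Proof of Theorem 3.1.* We begin with the second assertion. Let ℤ² act freely, preserving orientation, and suppose that all points of some non-empty open set have dense orbits. The union of these orbits is an invariant open set on which the action is minimal.

Let Ω be one of its components, and let G be the stabilizer of Ω. An element sending one point of Ω into Ω belongs to G, so G acts minimally on Ω. The group G is neither trivial nor cyclic, since the orbits of a Brouwer homeomorphism are closed and discrete. Hence G ≅ ℤ², contradicting Claim 9.1.

For the first assertion, suppose that ℤ² acts minimally on the plane. By Lemma 6.3, we may assume that it preserves orientation. The fixed point set of each element is closed and invariant, so each element acts as the identity or as a Brouwer homeomorphism.

The image of ℤ² in the homeomorphism group thus acts freely, and it is torsion-free by Theorem 2.1(1). As above, it is neither trivial nor cyclic. It is therefore isomorphic to ℤ², and Claim 9.1 with Ω = ℝ² gives a contradiction. □

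### 9.2 At least three punctures

*Proof of Theorem 3.2.* Suppose that the centre is infinite. Every homeomorphism of Σ = 𝕊² ∖ K extends to the sphere and permutes K. So there is a central element v ≠ Id that preserves orientation and fixes K pointwise. It has at least three fixed points, and hence infinite order by Kerékjártó's theorem.

For m ≥ 1, the fixed point set of vᵐ in Σ is closed, invariant under the whole group, and different from Σ. It is therefore empty. Thus the set of periodic points of v on the sphere is the finite set K.

By Proposition 8.3, v has no wandering point. This contradicts Theorem 2.2. □

### 9.3 The classification

*Proof of Corollary 3.3.* Replace the group by its image in the homeomorphism group, which does not increase the Hirsch length. By Lemma 6.3, we may then assume that it is torsion-free, nilpotent and orientation-preserving, and that it fixes each puncture. It is non-trivial, so its centre is infinite.

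- The case n ≥ 3 is excluded by Theorem 3.2.
- If n = 0, a non-trivial central element has a fixed point by the Lefschetz formula. Its fixed point set is then a non-empty proper closed invariant set, which is impossible.
- If n = 2, the group is not ℤ, by Proposition 7.1.
- If n = 1, the group is neither ℤ nor ℤ², by Theorem 3.1.

A non-trivial finitely generated torsion-free nilpotent group of Hirsch length at most two is ℤ or ℤ². This gives the stated bounds. The examples are in §5.1. □

## 10 At most one exceptional direction (Proposition 8.1)

*Proof.* Suppose that w₁ and w₂ are linearly independent and that neither acts properly on Ω. Set

$$u=w_1w_2^{-1},\qquad v=w_1w_2 .$$

Then uv = w₁² and u⁻¹v = w₂², so neither uv nor u⁻¹v acts properly on Ω.

The group H = ⟨u, v⟩ has finite index in G. It acts minimally on Ω by Lemma 6.3. Both u and v are Brouwer homeomorphisms, so we can choose an open disc O ⊂ Ω that is free for both. We now move singular pairs into O.

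**Returns in the direction of uv.** Let (x, y) be a singular pair for uv in Ω, with xⱼ → x, kⱼ → +∞ and (uv)^{kⱼ}(xⱼ) → y. By minimality, there are α, β ∈ H such that α(x) ∈ O and β(y) ∈ O.

For large j, both α(xⱼ) and β(uv)^{kⱼ}(xⱼ) lie in O. Write βα⁻¹ = uˢvᵗ. Since H is abelian, the element

$$u^{\,s+k_j}\,v^{\,t+k_j}$$

sends the first of these points to the second. The integers s and t do not depend on j, so both exponents are positive for large j. Hence there are a, m > 0 with

$$u^{a}v^{m}(O)\cap O\neq\emptyset .$$

**Returns in the direction of u⁻¹v.** Apply the same argument to a singular pair for u⁻¹v. It gives fixed integers s′, t′ and arbitrarily large k such that u^{s′−k}v^{t′+k}(O) meets O. Hence there are b, n > 0 with

$$u^{-b}v^{n}(O)\cap O\neq\emptyset .$$

These two returns contradict Lemma 6.2. □

## 11 Filling the holes (Lemma 8.2)

*Proof.* Call a closed Jordan domain *admissible* if its boundary lies in Ω. Let Ω̂ be the union of the interiors of the admissible domains. This open set contains Ω and is G-invariant.

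Let C ⊂ Ω̂ be compact, and cover it by the interiors of finitely many admissible domains. Since Ω is connected, their boundaries lie in the interior of one compact connected polygonal surface P ⊂ Ω. The outer boundary of P bounds an admissible domain whose interior contains C. It follows that Ω̂ is connected and simply connected, hence an open disc.

Now let w ≠ Id act properly on Ω, and let Δ be admissible. For large |k|, the curves ∂Δ and wᵏ(∂Δ) are disjoint. The domains Δ and wᵏ(Δ) are then disjoint or nested. If they were nested, Brouwer's fixed point theorem would give a fixed point of wᵏ, contrary to freeness. So they are disjoint.

Every compact subset of Ω̂ lies in an admissible domain, so w acts properly on Ω̂. □

## 12 Central elements do not wander (Proposition 8.3)

*Proof.* The non-wandering set of v in Σ is closed and G-invariant. It suffices to show that it is non-empty.

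Suppose that it is empty. Every ω-limit set of v is then contained in K, a finite set of fixed points. Consequently every forward orbit of v converges to a point of K.

**Cusps.** Let π: Σ̃ → Σ be the universal covering. For p ∈ K and 0 < t ≤ 1, let B_p(t) be the closed round disc of radius εt about p, with p removed. Here ε is small enough that the discs about different points of K are disjoint.

A *cusp* is a component of π⁻¹(B_p(1)) for some p ∈ K. For a cusp c, let B(c, t) be its part lying over B_p(t). This is a closed connected subset of Σ̃. There are countably many cusps, and they are pairwise disjoint. The stabilizer of a cusp in the deck group is cyclic.

Let G̃ be the group of all lifts of elements of G. It acts on the set of cusps. By continuity at the punctures, for every g ∈ G and every t there is an s such that

$$\tilde g\,(B(c,s))\subset B(\tilde g c,t)\quad\text{for every lift }\tilde g\text{ of }g\text{ and every cusp }c.\tag{2}$$

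**The destination of a point.** Fix a lift ṽ of v. Say that z ∈ Σ̃ has *destination* c if, for every t,

$$\tilde v^{\,n}(z)\in B(\tilde v^{\,n}c,\,t)\quad\text{for all large }n .$$

Every point has exactly one destination. Indeed, apply (2) to v with t = 1, obtaining some s. Since the orbit of π(z) converges to a puncture, there are an integer N and cusps cₙ such that ṽⁿ(z) ∈ B(cₙ, s) for n ≥ N. By (2), cₙ₊₁ = ṽcₙ. So c = ṽ⁻ᴺc_N is a destination of z. Uniqueness follows from the disjointness of the cusps.

Write ξ(z) for the destination of z.

**Equivariance.** Let g̃ be a lift of g ∈ G. Since v is central, g̃ₙ = ṽⁿg̃ṽ⁻ⁿ is again a lift of g.

Given t, choose s as in (2). If ξ(z) = c, then for large n,

$$\tilde v^{\,n}\tilde g(z)=\tilde g_n\tilde v^{\,n}(z)\in \tilde g_n\big(B(\tilde v^{\,n}c,s)\big)\subset B(\tilde g_n\tilde v^{\,n}c,\,t)=B(\tilde v^{\,n}\tilde g c,\,t).$$

Thus ξ(g̃z) = g̃ξ(z). In particular, ξ is equivariant under the deck group.

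**The destination is constant.** Each level set

$$\xi^{-1}(c)=\bigcup_{N}\ \bigcap_{n\ge N}\ \tilde v^{-n}\big(B(\tilde v^{\,n}c,1)\big)$$

is a countable union of closed sets. By Baire's theorem, one of these level sets has non-empty interior.

Let U be the union of the interiors of all the level sets. It is non-empty, open and G̃-invariant. It is therefore the full preimage of a non-empty G-invariant open subset of Σ. Minimality gives U = Σ̃.

So ξ is locally constant, and hence constant. Its value is a cusp fixed by the whole deck group. This is impossible, because π₁(Σ) is free of rank at least two and the stabilizer of a cusp is cyclic. □
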